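\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, amsfonts}
\usepackage{etoolbox}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\AtEndEnvironment{remark}{\null\hfill$\diamond$}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ES}{\operatorname{ES}}
\newcommand{\twr}{\operatorname{twr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\eps}{\varepsilon}

\title[Higher-order Erd\H{o}s--Szekeres numbers]
{Doubly exponential bounds for higher-order Erd\H{o}s--Szekeres numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The number $\ES_k(n)$, introduced by Eli\'a\v{s} and Matou\v{s}ek, is the least
$N$ such that any $N$ points in the plane with distinct abscissae contain $n$
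points whose divided differences of order $k$ all have the same sign.
It is known to be at most a tower of height $k$, and this height is correct for
$k\le 3$. Its growth for $k\ge4$ was left as an open problem.
We prove that for every fixed $k$ it is at most doubly exponential in a power
of $n$. We also prove that this power must grow linearly with $k$, and that
$\ES_4(n)=2^{2^{\Theta(n\log n)}}$.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:introduction}

Throughout, a \emph{point set} is a finite set of points $p=(x_p,y_p)\in\RR^2$
with distinct abscissae, ordered from left to right.
The \emph{divided difference} of order $k$ of a set $Q$ of $k+1$ points is
\[ [Q]=\sum_{p\in Q}\frac{y_p}{\prod_{q\in Q\smallsetminus\{p\}}(x_p-x_q)}. \]
A point set is \emph{$k$-monotone} if its divided differences of order $k$ are
all nonnegative or all nonpositive. Following Eli\'a\v{s} and Matou\v{s}ek
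\cite{EM}, let $\ES_k(n)$ be the least $N$ such that every set of $N$ points has
a $k$-monotone subset of $n$ points. The theorems of Erd\H{o}s and Szekeres
\cite{ES} on monotone sequences and on cups and caps give
\begin{equation}
\label{equation:classical}
\ES_1(n)\le n^2,\qquad \ES_2(n)\le 4^n.
\end{equation}

Set $\twr_1(x)=x$ and $\twr_{i+1}(x)=2^{\twr_i(x)}$. It is proved in \cite{EM}
that $\ES_k(n)\le\twr_k(O(n))$ for $k\ge2$ and that
$\ES_3(n)=\twr_3(\Theta(n))$. That paper asks for the order of $\ES_k(n)$ when
$k\ge4$, the natural guess being $\twr_k(\Theta(n))$.
Later work established this guess for two relaxations of the problem.
One replaces the signs $\sign[Q]$ by an abstract transitive or monotone
colouring \cite{MS, Balko}. The other regards them as orientations of the points
$(x,x^2,\ldots,x^{k-1},y)\in\RR^k$ and then allows arbitrary point sequences in
$\RR^k$ \cite{Suk, EMRS, BMP}.
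To our knowledge, for the original problem the upper bound has remained a tower
of height $k$, and the lower bound doubly exponential in $n$.

In this paper we show that the guess fails for every $k\ge4$: the height of the
tower stops at three. Logarithms are to base $2$. The numerical constants $c$ and
$C$ are positive and depend only on $k$.

\begin{theorem}
\label{theorem:upper}
For $3\le k<n$ we have
\[ \log\log\ES_k(n)\le
\begin{cases}
C\,n^{(k-1)/2}, & k \text{ odd},\\
C\,n^{(k-2)/2}\log n, & k \text{ even}.
\end{cases} \]
\end{theorem}

The exponent cannot be taken linear in $n$, as it is for $k=3$.

\begin{theorem}
\label{theorem:lower}
For $k\ge4$ and all sufficiently large $n$ we have
\[ \log\log\ES_k(n)\ge
c\,\max\left(n\log n,\; n^{\lfloor (k-1)/4\rfloor}\right). \]
\end{theorem}

Together the two theorems give
\[ \ES_4(n)=2^{2^{\Theta(n\log n)}},\qquad
\ES_k(n)=2^{2^{n^{\Theta(k)}}}\quad (k\ge4,\ n\to\infty). \]
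We do not determine the exact power of $n$ for $k\ge5$; see
Remark~\ref{remark:gap}.

\smallskip
The proof of Theorem~\ref{theorem:upper} resembles, and borrows the language of
moves and ranks from, the work of
Saldanha, Shapiro and Shapiro \cite{SSS} on zeros of Wronskians.
They lower the dimension of a configuration of vectors by normalizing and taking
differences. The moves for which this reduction breaks down are counted by a
separate bounded rank, so each induction step costs only a polynomial factor.
We argue similarly with divided differences. Either the problem reduces from order
$k$ to order $k-2$, or we can make a move which lowers a rank bounded by $2n$.
Each step thus multiplies the exponent by $O(n)$ instead of adding an
exponential.

Section~\ref{section:lacunary} combines the argument of Erd\H{o}s and Rado
\cite{ER}, in the geometric form of \cite{CFPSS, Suk}, with a passage to rapidly
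growing sequences as in Bukh and Matou\v{s}ek \cite{BM}.
The constructions for Theorem~\ref{theorem:lower} replace points by small
clusters, as does the example for $k=3$ in \cite{EM}, and their analysis is a
form of stepping-up \cite{EHR}. Exponents that grow with the uniformity also
occur, one exponential lower, for the semilinear hypergraphs of Jin and Tomon
\cite{JT}. The only result that we quote without proof is
\eqref{equation:classical}, apart from textbook facts on interpolation.

\bigskip

\section{General and lacunary versions}
\label{section:lacunary}

In this section we reduce the problem to point sets whose abscissae grow
geometrically.

For a set $Q$ of $k$ points, let $\varphi_Q$ be the polynomial of degree less
than $k$ through $Q$ and let $\omega_Q(x)=\prod_{q\in Q}(x-x_q)$.
For distinct $p,p'\notin Q$ we have the classical identities
\begin{gather}
\label{equation:newton}
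y_p=\varphi_Q(x_p)+[p,Q]\,\omega_Q(x_p),\\
\label{equation:recursion}
[p,p',Q]=\frac{[p',Q]-[p,Q]}{x_{p'}-x_p}.
\end{gather}
Subtracting a polynomial of degree less than $k$ from the ordinates does not
change the divided differences of order $k$.

A point set is \emph{generic} if none of its divided differences vanishes.
A small perturbation of the ordinates makes a set generic and creates no new
$k$-monotone subsets, so upper bounds need only be proved for generic sets.
For a point $o$ whose abscissa does not occur in $P$, set
\[ \partial_oP=\{(x_p,[o,p])\;|\;p\in P\}. \]
The divided difference of $Q$, computed in $\partial_oP$, equals $[o,Q]$.

Call a point set \emph{lacunary} if its abscissae are positive and each is at
least twice the preceding one. Let $L_k(n)$ be the least $N$ such that every
generic lacunary set of $N$ points has a $k$-monotone subset of $n$ points.
Clearly $n\le L_k(n)\le\ES_k(n)$.

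\begin{lemma}
\label{lemma:lacunary}
Let $2\le k<n$ and $m=2L_{k-1}(n)$. Then $\ES_k(n)\le 2\,(10k\,m^{3k})^m$.
\end{lemma}

\begin{proof}
Let $P_1$ be a generic set of $2(10k\,m^{3k})^m$ points. We construct sets
$P_1\supset\cdots\supset P_{m+1}$ and points $z_t\in P_t\smallsetminus P_{t+1}$
with $|P_{t+1}|\ge|P_t|/(10k\,m^{3k})$.

Given $P_t$, let $d_t>0$ be the length of the smallest interval containing its
abscissae. Divide this interval into five equal parts and keep only the points
over a most populated part. One end of the interval is at distance at least
$2d_t/5$ from that part; let $z_t$ be the point of $P_t$ over this end.

Now consider the polynomials $\varphi_Q$ with $Q\subseteq\{z_1,\ldots,z_t\}$ and
$|Q|=k$. There are at most $M=m^k$ of them, and no remaining point lies on their
graphs. The abscissae at which two graphs cross divide the line into at most
$kM^2$ points and open intervals. Over each of these the order of the
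polynomials is constant. Hence the vector of signs of $y_p-\varphi_Q(x_p)$ takes
at most $kM^2(M+1)\le2k\,m^{3k}$ values. Let $P_{t+1}$ be a largest class of
remaining points with the same vector.

Choose $o\in P_{m+1}$. We have
$|x_{z_t}-x_o|\ge 2d_t/5\ge 2d_{t+1}\ge2|x_{z_{t+1}}-x_o|$ for $t<m$.
At least half of the $z_t$ lie on one side of $o$. After a translation, and a
reflection if needed, $x_o=0$ and these points form a lacunary set $Z$.
Applying the definition of $L_{k-1}(n)$ to $\partial_oZ$, we find $H\subseteq Z$
with $|H|=n$ such that $[o,Q]$ has the same sign for all $k$-subsets
$Q\subset H$.

Take $k+1$ points of $H$. Let $z_t$ be the one chosen last and let $Q$ consist of
the others. Both $z_t$ and $o$ belong to $P_t$, so they are on the same side of
the graph of $\varphi_Q$. Both are to the left of $Q$.
By \eqref{equation:newton}, $\sign[z_t,Q]=\sign[o,Q]$. Thus $H$ is $k$-monotone.
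\end{proof}

\bigskip

\section{Ranks}
\label{section:ranks}

Fix $k$. We say that there is a \emph{move} from a point set $S$ to a subset $B$
if there exist a point $a\in S\smallsetminus B$, the \emph{pivot}, and a sign
$\sigma\in\{\pm1\}$ such that $\sign[a,Q]=\sigma$ for all $k$-subsets
$Q\subseteq B$. The \emph{rank} $\rk(S)$ is the greatest length of a sequence of
consecutive moves starting at $S$.

\begin{lemma}
\label{lemma:rank}
If $S$ has no $k$-monotone subset of $n$ points, then $\rk(S)\le2n-2$.
\end{lemma}

\begin{proof}
Among $2n-1$ consecutive moves, $n$ have the same sign $\sigma$. Take $k+1$ of
their pivots. The last $k$ belong to the set produced by the move of the first,
so the divided difference has sign $\sigma$. These $n$ pivots therefore form a
$k$-monotone set.
\end{proof}

In a lacunary set, interpolating polynomials can be extrapolated to the left with
bounded error. This gives a supply of moves.

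\begin{lemma}
\label{lemma:move}
Let $k\ge2$ and let $S$ be lacunary. Suppose that $S$ contains, from left to
right, two points $p_0,p_1$, a nonempty set $B_0$, and a set $R$ of $k-1$ points.
Suppose that $[p_0,p,R]$ and $[p_1,p,R]$ have strictly opposite signs for every
$p\in B_0$. Then there is a move from $S$ to a set $B$ with
$|B|\ge|B_0|/(k4^k)$.
\end{lemma}

\begin{proof}
Set $g(p)=[p,R]$ and $\Lambda=k4^k$. By \eqref{equation:recursion}, for
$p\in B_0$ the number $g(p)$ lies strictly between $g(p_0)$ and $g(p_1)$.
Divide the interval between these two values into $\Lambda$ equal parts, of
length $2\eta$. One part, with midpoint $\gamma$, contains $g(p)$ for all $p$ in
a set $B\subseteq B_0$ with $|B|\ge|B_0|/\Lambda$. We have $|g(p)-\gamma|\le\eta$
on $B$, while $|g(a)-\gamma|\ge\Lambda\eta$ for some $a\in\{p_0,p_1\}$.

Subtract the polynomial $\varphi_R+\gamma\,\omega_R$, of degree less than $k$,
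from all ordinates. By \eqref{equation:newton}, the new ordinate of $p\notin R$ is
\[ r(p)=(g(p)-\gamma)\,\omega_R(x_p). \]
Set $W=\prod_{q\in R}x_q$. For $p\in S$ to the left of $R$, lacunarity gives
$2^{1-k}W\le|\omega_R(x_p)|\le W$. Hence
\[ |r(a)|\ge 2^{1-k}\Lambda\,\eta W=k2^{k+1}\eta W,\qquad
|r(p)|\le\eta W\quad(p\in B). \]

Let $Q\subseteq B$ have $k$ points. By \eqref{equation:newton} and Lagrange's
formula,
\[ [a,Q]\,\omega_Q(x_a)=r(a)-\sum_{q\in Q}r(q)
\prod_{q'\in Q\smallsetminus\{q\}}\frac{x_a-x_{q'}}{x_q-x_{q'}}. \]
Here $|x_a-x_{q'}|\le x_{q'}$ and $|x_q-x_{q'}|\ge x_{q'}/2$. So the sum has
absolute value at most $k2^{k-1}\eta W<|r(a)|$.
Therefore $\sign[a,Q]=(-1)^k\sign r(a)$, which does not depend on $Q$.
\end{proof}

\bigskip

\section{Step lemma}
\label{section:step}

Theorem~\ref{theorem:upper} follows by induction from the next estimate.

\begin{lemma}
\label{lemma:step}
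Let $3\le k<n$ and $m=L_{k-2}(n)+2$. Then
\[ L_k(n)\le m\,\bigl(2k4^k\,m^{k+2}\bigr)^{2n}. \]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{theorem:upper}]
Lemma~\ref{lemma:step} gives $\log L_k(n)\le Cn\log L_{k-2}(n)$.
Starting from \eqref{equation:classical}, we obtain
\[ \log L_{2j}(n)\le Cn^j,\qquad \log L_{2j+1}(n)\le Cn^j\log n. \]
By Lemma~\ref{lemma:lacunary}, $\log\log\ES_k(n)\le 2\log L_{k-1}(n)+C$,
and the theorem follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:step}]
Set $\delta=(2k4^k\,m^{k+2})^{-1}$. Suppose that $P$ is a generic lacunary set of
$m\delta^{-2n}$ points with no $k$-monotone subset of $n$ points.
Call a set of $k+2$ points $p_0<\cdots<p_{k+1}$ of $P$ \emph{left unstable} if
\[ \sign[p_0,p_2,\ldots,p_{k+1}]\ne\sign[p_1,p_2,\ldots,p_{k+1}], \]
and \emph{right unstable} if
\[ \sign[p_0,\ldots,p_{k-1},p_k]\ne\sign[p_0,\ldots,p_{k-1},p_{k+1}]. \]

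We first claim that every $T\subseteq P$ with $|T|=m$ contains an unstable set.
Suppose it does not. Let $o$ and $e$ be the first and last points of $T$, and set
$T'=T\smallsetminus\{o,e\}$. For $q_0<\cdots<q_k$ in $T'$ we have
\begin{equation}
\label{equation:stable}
\sign[q_0,\ldots,q_k]=\sign[o,q_1,\ldots,q_k]=\sign[o,q_1,\ldots,q_{k-1},e].
\end{equation}
The points $(x_q,[o,q,e])$, $q\in T'$, are obtained by applying the operation
$\partial$ twice. They form a generic lacunary set of $L_{k-2}(n)$ points, whose
divided differences of order $k-2$ are the numbers $[o,Q,e]$. It has a
$(k-2)$-monotone subset of $n$ points. By \eqref{equation:stable}, the
corresponding subset of $T'$ is $k$-monotone, a contradiction.

Next let $S\subseteq P$ have $s\ge m$ points. By the claim and double counting,
the number of unstable subsets of $S$ is at least
\[ \binom{s}{k+2}\Big/\binom{m}{k+2}\ge(s/m)^{k+2}. \]
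The map $(x,y)\mapsto(1/x,\,y/x^{k-1})$ preserves lacunarity and reverses the
order. It multiplies a divided difference $[Q]$ of order $k$ by
$(-1)^k\prod_{q\in Q}x_q$. It therefore preserves moves and exchanges the two
kinds of instability. So we may assume that at least $(s/m)^{k+2}/2$ subsets are
left unstable.

Group these subsets according to $(p_0,p_1,p_3,\ldots,p_{k+1})$. There are at most
$s^{k+1}$ groups. In one of them $p_2$ runs through a set $B_0$ of at least
$s/(2m^{k+2})$ points. Lemma~\ref{lemma:move} now gives a move from $S$ to a set
of at least $\delta s$ points.

Starting from $P$, we can make $2n$ such moves in succession. Thus
$\rk(P)\ge2n$, contrary to Lemma~\ref{lemma:rank}.
\end{proof}

\bigskip

\section{Clusters}
\label{section:clusters}

We turn to lower bounds. Theorem~\ref{theorem:lower} is a consequence of the
following two propositions, which are proved in
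Sections~\ref{section:four} and \ref{section:large}.

\begin{prop}
\label{prop:four}
For large $n$ we have $\log\log\ES_4(n)\ge c\,n\log n$.
\end{prop}

\begin{prop}
\label{prop:large}
For $k=4\ell+1$, $\ell\ge1$, and large $n$ we have
$\log\log\ES_k(n)\ge c\,n^{\ell}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{theorem:lower}]
It is enough to show that $\ES_{k+1}(2n)\ge\ES_k(n)$. Consider $2n$ points whose
divided differences of order $k+1$ are, say, nonnegative.
By \eqref{equation:recursion}, a divided difference of order $k$ does not
decrease when one of its points is replaced by a point further to the right.
So those of the left half are at most those of the right half.
Hence one of the two halves is $k$-monotone.
\end{proof}

Both constructions use the same operation.
A \emph{decorated set} $X$ is a finite set of real \emph{nodes} $u$, each carrying
a real polynomial $f_u$. For a tuple $Q=(u_0,\ldots,u_r)$ of nodes, possibly with
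repetitions, set
\[ [Q]_X=\sum_{u}\Res_{v=u}\frac{f_u(v)}{\prod_i(v-u_i)}. \]
For distinct nodes this is the divided difference of the points $(u,f_u(u))$.
We regard a point set as a decorated set with constant polynomials.

Let $Y$ be another decorated set, with nodes $z$ and polynomials $g_z$.
For small $\eps>0$ and $\kappa\in\RR$, let $Z$ be the decorated set with nodes
$u+\eps z$ and polynomials
\[ f_u(v)+\kappa\,g_z\bigl((v-u)/\eps\bigr). \]
Consider a tuple $Q=(u_i+\eps z_i)_i$ of nodes of $Z$ and set $\bar Q=(u_i)_i$.
For each $u$ occurring in $\bar Q$, let $Q_u$ be the tuple of those $z_i$ with
$u_i=u$ and let $s_u$ be its length. Set
$h_u(v)=\prod_{u_i\ne u}(v-u_i)^{-1}$.

\begin{lemma}
\label{lemma:cluster}
As $\eps\to0$, with implied constants independent of $\kappa$,
\[ [Q]_Z=[\bar Q]_X+O(\eps)+
\kappa\sum_u\eps^{1-s_u}\bigl(h_u(u)\,[Q_u]_Y+O(\eps)\bigr). \]
\end{lemma}

\begin{proof}
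The contribution of $f_u$ is an integral over a fixed small circle around $u$.
It is analytic in $\eps$ at $\eps=0$, and these contributions give the first two
terms. In the contribution of the $g_z$ near $u$, substitute $v=u+\eps\zeta$.
The factors with $u_i=u$, together with $dv$, give
$\eps^{1-s_u}d\zeta/\prod(\zeta-z_i)$. The other factors give $h_u(u)+O(\eps)$.
\end{proof}

\bigskip

\section{Order four}
\label{section:four}

\begin{lemma}
\label{lemma:power}
Let $A$ be a generic point set whose $4$-monotone subsets have at most $a$
points, and let $t\ge1$. There is a generic set of $|A|^t$ points whose
$4$-monotone subsets have at most $\max(a+3,\,24t)$ points.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:four}]
Start with a generic set of two points, $a=\lfloor n/2\rfloor$ and
$t=\lfloor n/48\rfloor$. Apply the lemma $\lfloor n/7\rfloor$ times.
The resulting set has no $4$-monotone subset of $n$ points, and the double
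logarithm of its size is $\lfloor n/7\rfloor\log t$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:power}]
Write the points of $A$ as $(u,\alpha(u))$. Add a large multiple of $u^3$ to
$\alpha$ and then multiply by a small positive number. This keeps the signs in
order four, makes all divided differences of order three positive, and makes
$\alpha$ as small as we wish. Let $X$ have the nodes $u$ and the polynomials
$f_u(v)=\alpha(u)+v-u$.

Let $P_0$ be a single point. Given $P_{j-1}$, form $Z$ with $Y=P_{j-1}$,
$\kappa=\eps^{5/2}$ and $\eps$ sufficiently small. Let $P_j$ be a small generic
perturbation of its point set. Before the perturbation, $P_j$ consists of the
images of $P_{j-1}$ under the maps
\[ (x,y)\mapsto\bigl(u+\eps x,\;\alpha(u)+\eps x+\eps^{5/2}y\bigr), \]
which preserve signs in orders three and four.

Call $P_t$ a \emph{cluster} of depth $0$. The copies of $P_{t-1}$ in it are its
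\emph{children}, clusters of depth $1$, and so on.
For points of one cluster we have the following rules.
\begin{enumerate}
\item[(a)] Four or five points in distinct children have the same sign as the
corresponding points of $A$.
\item[(b)] Two points in one child, together with three points in three other
children of which $r$ lie to the right, have sign $(-1)^r$.
\item[(c)] Three points in one child and a fourth outside it have sign $-1$.
\item[(d)] Three points in one child and two more outside it have sign $+1$ if
both lie to the right, and $-1$ if both lie to the left.
\item[(e)] If four points $Q$ lie in one child and $p$ lies outside it, then
$\sign[p,Q]$ is $\sign[Q]$ for $p$ on the left and $-\sign[Q]$ for $p$ on the
right.
\end{enumerate}
Indeed, in (e) the term of order $\eps^{-1/2}$ in Lemma~\ref{lemma:cluster}
dominates. In the other cases all $s_u\le3$, so the divided difference tends to
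$[\bar Q]_X$. This gives (a). Up to terms linear in $\alpha$, a simple node
contributes $0$ to $[\bar Q]_X$, a double node contributes $h_u(u)$, and a triple
node contributes $h_u'(u)$. Let $u$ be the node of the distinguished child.
We obtain $h_u(u)$ in case (b) and $-(u-u')^{-2}$ in case (c). In case (d) we
obtain
\[ \frac{u'+u''-2u}{(u-u')^2(u-u'')^2}\qquad\text{or}\qquad\frac{3}{(u'-u)^3}, \]
according as the two other points lie over distinct nodes $u',u''$ or over the
same node $u'$.

Rules (d) and (e) remain true with an arbitrary cluster $K$ in place of the
child. For (e), work in the smallest cluster containing the five points.
For (d), work in the smallest cluster containing $K$ and the nearer of the two
outside points. If it contains the farther one as well, use (d). Otherwise use
(c) and (e).

Let $H\subseteq P_t$ be $4$-monotone. Suppose first that $H$ meets at least five
children of some cluster $K$. By (a) it meets at most $a$ children.
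By (b), a child containing two points of $H$ must be the first or the last child
met by $H$, since otherwise both parities of $r$ occur.
Neither of these two children contains three points of $H$, since (b) and (d)
would give opposite signs. Hence $|H\cap K|\le a+2$.

Four points of $H$ in distinct children of $K$ have sign $+1$ by (a). By (e),
adding a point to the right of $K$ gives $-1$ and adding a point to the left
gives $+1$. So $H$ does not extend to both sides of $K$. By (d) it does not have
two points on the same side of $K$ either. Thus $|H|\le a+3$.

Suppose now that $H$ meets at most four children of each cluster, and that
$|H|\ge4$. Call a cluster \emph{heavy} if it contains at least four points of
$H$. By (e), a heavy cluster contains the first or the last point of $H$.
So there are at most two heavy clusters of each depth less than $t$, and none of
depth $t$. Every point of $H$ lies in a non-heavy child of a heavy cluster.
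Hence $|H|\le 2t\cdot4\cdot3=24t$.
\end{proof}

\bigskip

\section{Large orders}
\label{section:large}

Let $k=4\ell+1$ and $s_0=2\ell+1$. Define signs
$\sigma_j=(-1)^{\lfloor j/2\rfloor}$, so that $\sigma_{j+2}=-\sigma_j$, and
\emph{windows}
\[ W_g=[s_0-2g+1,\;s_0+2g-1]\subseteq[2,k-1],\qquad 1\le g\le\ell. \]
A \emph{pattern} is a bracketed expression formed from the symbols $\varnothing$
and $\bullet$ by means of binary operations $*_1,\ldots,*_\ell$.
The occurrences of $\bullet$ are its \emph{levels}. The occurrences of $*_g$ are
its \emph{cuts}, and such a cut has window $W_g$.
A \emph{word} assigns $0$ or $1$ to each level and is read from left to right.
In this section a \emph{cluster} is the set of all words with a given prefix.
Its two \emph{children} are obtained by specifying the next letter.

A \emph{caterpillar} is a tuple $Q=(q_0,\ldots,q_r)$ of words with the following
form. Some initial entries, possibly $q_0$ alone, are equal to $q_0$. The levels
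at which the subsequent entries first differ from $q_0$ go strictly from right to
left. The \emph{position} of a cut is the number of entries which agree with
$q_0$ at all levels to the left of that cut. Positions weakly decrease from left
to right. Call $Q$ \emph{admissible} if some cut has position $s_0$.

For admissible $Q$ we define a number $s(Q)$ by a search, starting at the
outermost cut. If the position of the current cut lies in its window, stop and
let $s(Q)$ be this position. If it is below the window, pass to the left operand.
If it is above, pass to the right operand. Every window contains $s_0$, so the
chosen operand still contains a cut of position $s_0$. The search therefore stops
at a cut.

\begin{lemma}
\label{lemma:realize}
For every pattern there is a decorated set with nodes $x_w$, indexed by the words
and ordered lexicographically, such that every admissible caterpillar $Q$ with at
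most $k+1$ entries satisfies
\begin{equation}
\label{equation:sign}
\sign[Q]=\sigma_{s-1}\prod_{i\ge s}\sign(x_{q_0}-x_{q_i}),\qquad s=s(Q).
\end{equation}
\end{lemma}

\begin{proof}
For $\varnothing$ take one node and for $\bullet$ take two, with zero
polynomials. There are no cuts and nothing to prove.
Let $X$ and $Y$ be decorated sets for patterns $E'$ and $E''$, and consider
$E'*_gE''$, where $W_g=[a,b]$. For a large constant $\Lambda$ set
\[ \psi(v)=\sum_{j=a-1}^{b-1}\sigma_j\Lambda^jv^j. \]
Let $Z$ have the nodes $u+\eps z$ and the polynomials
\[ f_u(v)+\eps^{-1/2}\psi(v-u)+\eps^{b-1}g_z\bigl((v-u)/\eps\bigr). \]

Let $Q$ be admissible and let $s$ now denote the position of the outermost cut.
The first $s$ entries of $Q$ lie over one node $u$ of $X$, and the remaining
entries lie over distinct other nodes. The tuples $\bar Q$ and $Q_u$ are
caterpillars for $E'$ and $E''$, and the cuts keep their positions.
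Apply Lemma~\ref{lemma:cluster}, treating the term with $\psi$ separately.
Since $\psi(0)=0$ and $b\ge2$, we obtain
\[ [Q]_Z=[\bar Q]_X+\eps^{-1/2}\beta+
\eps^{b-s}\bigl(h_u(u)[Q_u]_Y+O(\eps)\bigr)+O(\eps^{1/2}), \]
where $\beta$ is the coefficient of $(v-u)^{s-1}$ in $\psi(v-u)h_u(v)$.
Note that $\sign h_u(u)=\prod_{i\ge s}\sign(x_{q_0}-x_{q_i})$.

If $s<a$, then $\beta=0$ and $[Q]_Z\to[\bar Q]_X$. Here $\bar Q$ is admissible,
and induction applies. If $a\le s\le b$, then
$\beta=\sigma_{s-1}\Lambda^{s-1}h_u(u)+O(\Lambda^{s-2})$. This has the required
sign for large $\Lambda$, and its term dominates. If $s>b$, then $Q_u$ is
admissible and the term with $[Q_u]_Y$ dominates, so induction applies again.
There are finitely many $Q$, so we may choose first $\Lambda$ and then $\eps$.
\end{proof}

Let $T$ be a set of $k$ levels. Consider a caterpillar of $k+1$ distinct words
which first differ from $q_0$ at the levels of $T$. The position of a cut is then
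one more than the number of elements of $T$ to its right. Any two levels are
separated by a cut, so the caterpillar is admissible. We denote the result of the
search by $s(T)$. Call a set $S$ of levels \emph{flat} if there are no $k$-subsets
$T,T'\subseteq S$ with $s(T')=s(T)+2$.

\begin{lemma}
\label{lemma:flat}
For every $D\ge1$ there is a pattern with $2^{D^\ell}$ levels whose flat sets have
at most $CD$ elements.
\end{lemma}

\begin{proof}
Set $E_{g,0}=\bullet$ and $E_{1,d+1}=E_{1,d}*_1E_{1,d}$. For $g\ge2$, obtain
$E_{g,d+1}$ from $E_{g-1,D}$ by substituting the \emph{block}
\[ \varnothing*_g\bigl(E_{g,d}*_g\varnothing\bigr) \]
for each level. Then $E_{g,d}$ has $2^{dD^{g-1}}$ levels and uses only the windows
$W_1,\ldots,W_g$. Let $F_{g,d}$ be the greatest size of a flat set in $E_{g,d}$.
If $T$ lies in a subexpression, every cut outside it has position $1$ or $k+1$,
so the search enters that subexpression. Hence flat sets restrict to flat sets of
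subexpressions.

In $E_{1,d+1}$, a flat set cannot have $k$ elements on each side of the outermost
cut. Otherwise we could give that cut either of the positions $s_0-1$ and
$s_0+1$. Thus $F_{1,d+1}\le F_{1,d}+k$.

Now let $g\ge2$, $W_g=[a,b]$, and let $S$ be flat in $E_{g,d+1}$.
Call the cuts coming from $E_{g-1,D}$ \emph{outer}. Their windows lie in
$[a+2,b-2]$.

Suppose that each block contains fewer than $k$ elements of $S$. Choose one
element in each block met by $S$. For $k$ of the chosen elements some outer cut
has position $s_0$, so the search stops at an outer cut. The chosen elements thus
give a flat set in $E_{g-1,D}$, and $|S|\le kF_{g-1,D}$.

Suppose instead that some block contains $k$ elements of $S$.
We claim that $S$ has at most $a$ elements to the right of this block.
If it has more, form $T$ from $a-1$ of them and complete it inside the block.
The outer cuts on the left of the block have position $k+1$, and those on the
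right have position at most $a$. So the search enters the block and stops at the
cut on its right end, with $s(T)=a$. Form $T'$ in the same way with $a+1$
elements on the right. The search now stops either at an outer cut of position
$a+2$ or at the cut on the right end of the block. In both cases $s(T')=a+2$, a
contradiction.

Similarly, $S$ has at most $k-b+2$ elements to the left of the block. Otherwise
take $b-1$, respectively $b-3$, elements in the block and the rest on its left.
The search gives $b$, respectively $b-2$.

We conclude that
\[ F_{g,d+1}\le\max\bigl(F_{g,d}+2k,\;kF_{g-1,D}\bigr). \]
By induction $F_{\ell,D}\le CD$, so $E_{\ell,D}$ is the desired pattern.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
Apply Lemma~\ref{lemma:realize} to the pattern of Lemma~\ref{lemma:flat}.
The resulting point set has $2^{2^{D^\ell}}$ points, which we identify with words.
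It suffices to show that a $k$-monotone subset $H$ has $O(D)$ points.
We may assume that $|H|\ge2^k$.

Call a cluster \emph{heavy} if it contains at least $2^k$ points of $H$.
Passing repeatedly to the more populated child, we find in a heavy cluster a
caterpillar of $k$ distinct points of $H$. Suppose that $H$ has a point on each
side of this cluster. Append either point as the last entry.
The position of each cut is the same for the two caterpillars, unless it is at
least $k$ for both, in which case it is above the window.
So the two searches agree, and \eqref{equation:sign} gives opposite signs.
Therefore every heavy cluster contains the first or the last point of $H$.

Let $q_0$ be the first point of $H$. Let $S$ be the set of levels at which points
of $H$ first differ from $q_0$. Each $k$-subset $T\subseteq S$ comes from a
caterpillar in $H$ starting at $q_0$. By \eqref{equation:sign} its sign is
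$\sigma_{s-1}(-1)^{k+1-s}$, where $s=s(T)$. This expression changes sign when $s$
increases by $2$, so $S$ is flat. The set $S'$ defined in the same way by the last
point of $H$ is flat as well, the sign now being $\sigma_{s-1}$.

For $p\in H$, consider the smallest heavy cluster containing $p$.
The child containing $p$ is not heavy, so both children meet $H$.
This cluster contains the first or the last point of $H$, and so it is determined
by an element of $S$ or of $S'$. Hence
\[ |H|\le 2^{k+1}\bigl(|S|+|S'|\bigr)=O(D). \]
Taking $D=\lfloor cn\rfloor$ with $c$ small completes the proof.
\end{proof}

\begin{remark}
\label{remark:gap}
For $k\ge5$ our bounds on $\log\log\ES_k(n)$ do not match. The first case is
\[ c\,n\log n\le\log\log\ES_5(n)\le C\,n^2. \]
In general the power of $n$ lies between $\lfloor(k-1)/4\rfloor$ and
$\lfloor(k-1)/2\rfloor$. Lemma~\ref{lemma:lacunary} retains only the points on one
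side of $o$, whereas the construction of Section~\ref{section:large} has to defeat
caterpillars running in both directions. This is why its windows grow by two
positions at each end. We do not know which estimate is closer to the truth.
\end{remark}

\end{document}
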